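\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
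\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cv}{cv}

\title[Spectral rigidity without regularity assumptions]{Spectral rigidity for addition of random matrices\\ without regularity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=A+UBU^*$, where $A$ and $B$ are arbitrary Hermitian $N\times N$ matrices and $U$ is a Haar unitary. We prove that the averaged local law for $H$ holds at every point $E+\ii\eta$ of the upper half-plane, with an error of order $1/(N\eta)$ and an exponential tail. The constants are absolute, and there is no factor $N^\epsilon$ or $\log N$. We also prove that the Kolmogorov distance between the eigenvalue distribution of $H$ and the free additive convolution is $O(\log N/N)$, which is the optimal order, and that the gaps of the free convolution separate the eigenvalues exactly. Previous results of comparable precision were confined to the regular bulk and to square-root edges, and lost a factor $N^\epsilon$. The proof reveals the eigenvectors of $UBU^*$ one at a time and needs no quantitative stability of the subordination equations. It also covers Haar orthogonal matrices.
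\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Voiculescu \cite{Voi}, the eigenvalue distribution of $H=A+UBU^*$ is close, in large dimension $N$, to the free additive convolution $\mu_A\boxplus\mu_B$ of the eigenvalue distributions of $A$ and $B$. A \emph{local law} states that the approximation persists on small spectral scales $\eta$. The first local laws for this model are due to Kargin \cite{Kar1,Kar2}. Bao, Erd\H os and Schnelli \cite{BES1,BES2,BES3} reached the scale $N^{-1+\epsilon}$ and the precision $N^\epsilon/(N\eta)$ in the regular bulk, where the limiting density is bounded above and below.

The closest work to ours is their paper \cite{BES4}, which obtains the same precision, and eigenvalue rigidity, at an extreme edge of the spectrum. It assumes that $\mu_A$ and $\mu_B$ lie within L\'evy distance $N^{-1+\epsilon}$ of two fixed densities. Each density must be supported on one interval and behave at the edge like a power with exponent in $(-1,1)$, one of them must have a bounded Stieltjes transform, and outliers at that edge are excluded. These local laws are the input for bulk universality \cite{CL}, the Tracy--Widom limit \cite{JP} and mesoscopic central limit theorems \cite{BSX}.

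A general free convolution can have atoms, interior edges, cusps and points of unbounded density; see \cite{MS,Mor} for the multi-cut case. When $A$ and $B$ vary with $N$, such features can occur on every scale. Much less is known in this generality. Chatterjee \cite{Cha} showed for arbitrary $A$ and $B$ that the empirical distribution function concentrates around its mean on the scale $(\log N/N)^{1/2}$. The absence of outliers, or their location, was determined with precision $o(1)$ in \cite{CM,BBCF}.

In this paper we show that no assumption is needed and that the factor $N^\epsilon$ can be removed. For all $A$, $B$, $N$ and all spectral parameters, the error in the local law is $O(1/(N\eta))$, with absolute constants. Estimates free of logarithms were known for Wigner matrices \cite{CMS} and $\beta$-ensembles \cite{BMP}. For the present model they appear to be new even in the regular bulk. We further obtain the rate $\log N/N$ in Voiculescu's theorem, uniformly in $A$ and $B$, and a quantitative form of exact separation in the sense of Bai and Silverstein \cite{BS}.

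The earlier proofs derive approximate subordination equations and invert them. This requires stability, which is where the assumptions enter. We instead compare $\log\det(H-z)$ with its free counterpart along a martingale. Two devices remove the logarithmic losses. The first is an induction on the number of eigenvalues in the spectral window: the defect of the subordination equation along the martingale is itself the error of a local law on a coarser scale. The second is that the problem reproduces itself under conditioning, so that a bound with probability $3/4$, valid for all data, implies an exponential tail.

Several ingredients come from elsewhere. The fixed point approach to subordination is from \cite{BB}, and a related variational formula for the logarithmic potential is in \cite{CBG}. The factorization into centered variables is the one behind the proofs of the additivity of the $R$-transform by Haagerup \cite{Haa} and Lehner \cite{Leh}. Our martingale is a discrete analogue of the method of characteristics \cite{HL,vSW}, and a column-by-column factorization of Haar determinants was used in \cite{BHNY}. The passage to exponential tails is the argument of John and Nirenberg \cite{JN}.

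The results are stated in Section~\ref{s:main}. Section~\ref{s:det} contains the deterministic preparations, and Section~\ref{s:structure} introduces the martingale and outlines the argument. The proofs occupy Sections~\ref{s:step}--\ref{s:rig}.

\emph{Notation:} The letters $c,C$ denote positive absolute constants, which may differ between occurrences. The constants in $O(\cdot)$ are absolute too, and $p\sim q$ means $c|q|\le|p|\le C|q|$. We write $\Tr$ for the trace and $\tr$ for the trace divided by the dimension of the space on which the operator acts. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. We set $\Re Z=(Z+Z^*)/2$, $\C^+=\{\Im z>0\}$ and $\HH=\{\Re w>0\}$.

\section{The model and the main results}\label{s:main}

\subsection{The model}
Let $N\ge1$. Either $A,B$ are deterministic Hermitian $N\times N$ matrices and $U$ is Haar unitary, or $A,B$ are real symmetric and $U$ is Haar orthogonal. We may assume that $B$ is diagonal. Put
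\[
H=A+UBU^*,\qquad G(z)=(H-z)^{-1},\qquad z=E+\ii\eta .
\]
Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, and let $\mu_A,\mu_B,\mu_H$ be the empirical eigenvalue distributions. We abbreviate
\[
\mu=\mu_A\boxplus\mu_B,\qquad m(z)=\int\frac{\dd\mu(\lambda)}{\lambda-z},
\]
and write $F$ and $F_H$ for the distribution functions of $\mu$ and $\mu_H$. The only fact from free probability that we use is the following.

\begin{pro}[Theorem 4.1 in \cite{BB}]
There are analytic functions $\omega_A,\omega_B:\C^+\to\C^+$ with $\Im\omega_\iota(z)\ge\Im z$ and $\omega_\iota(\ii\eta)/\ii\eta\to1$ as $\eta\to\infty$, for $\iota=A,B$, such that
\begin{equation}\label{sub}
\tr(A-\omega_B)^{-1}=\tr(B-\omega_A)^{-1}=m,\qquad \omega_A+\omega_B-z=-1/m .
\end{equation}
\end{pro}

We extend these functions to the lower half-plane by reflection. For real $E\notin\supp\mu$ we set
\[
d(E)=\dist(E,\supp\mu),\qquad \NN(E)=N\,d(E)^2\int\frac{\dd\mu(\lambda)}{(\lambda-E)^2}.
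\]
Thus $\NN(E)$ is a smoothed count of the eigenvalues that $\mu$ predicts at distance of order $d(E)$ from $E$.

\subsection{Main results}
All statements below hold for every $N$, $A$ and $B$.

\begin{thm}[Local law]\label{t:local}
Let $D$ be a deterministic complex matrix with $\|D\|\le1$. For all $z=E+\ii\eta\in\C^+$ and $t\ge0$,
\begin{equation}\label{local}
\P\Big(\big|\tr D\big(G(z)-(A-\omega_B(z))^{-1}\big)\big|>\frac t{N\eta}\Big)\le2e^{-ct}.
\end{equation}
If $E\notin\supp\mu$, then also
\begin{equation}\label{outside}
\P\Big(\big|\tr D\big(G(z)-(A-\omega_B(z))^{-1}\big)\big|>\frac t{N(d(E)+\eta)}\Big)\le2e^{-ct}+Ce^{-\NN(E)^c}.
\end{equation}
For $D=I$ these are estimates on $\tr G(z)-m(z)$.
\end{thm}

\begin{thm}[Rate of convergence]\label{t:rate}
For all $t\ge0$,
\[
\P\Big(\sup_{E\in\R}|F_H(E)-F(E)|>\frac{C\log(2N)+t}N\Big)\le e^{-ct}.
\]
\end{thm}

\begin{thm}[Exact separation]\label{t:sep}
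Let $E\in\R\setminus\supp\mu$. With probability at least $1-Ce^{-\NN(E)^c}$, we have $F_H=F$ on the interval $[E-d(E)/2,E+d(E)/2]$. In particular, $H$ then has no eigenvalue in its interior.
\end{thm}

Let $\gamma_j=\min\{E:F(E)\ge j/N\}$ for $1\le j\le N$, with $\gamma_j=-\infty$ for $j<1$ and $\gamma_j=\infty$ for $j>N$. Let $E_-=\min\supp\mu$.

\begin{cor}[Rigidity]\label{c:rig}
Let $t\ge0$ and $l=\lceil C\log(2N)+t\rceil$. With probability at least $1-e^{-ct}$, we have $\gamma_{j-l}\le\lambda_j\le\gamma_{j+l}$ for all $j$. Moreover,
\[
\P\big(\lambda_1<E_--(\gamma_j-E_-)\big)\le Ce^{-j^c},\qquad 1\le j\le N,
\]
and the symmetric statement holds for $\lambda_N$.
\end{cor}

\begin{rem}
At a square-root edge, $\NN(E)$ is of order $Nd(E)^{3/2}$, so Theorem~\ref{t:sep} becomes effective at distance $N^{-2/3}$. Together with the deterministic description of $\mu$ in \cite[Section 3]{BES4}, our results therefore contain the edge local law and the rigidity theorems of that paper. If we only know that $\|A\|,\|B\|\le1$, then $\NN(E)\ge Nd(E)^2/25$ for $d(E)\le1$. This gives the scale $N^{-1/2}$ on which outliers fluctuate.
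\end{rem}

\begin{rem}
The order $1/(N\eta)$ is optimal, by the central limit theorem of \cite{BSX}. So is the order $\log N/N$. Indeed, if $A=B$ is a projection of rank $N/2$ and $U$ is unitary, the eigenvalues of $H$ are $1\pm\sqrt{s_j}$, where the $s_j$ form a Jacobi unitary ensemble. The maximal deviation of its counting function is of order $\log N$ \cite{DL}. We do not claim that the tails are optimal. In Theorem~\ref{t:sep} we expect the bound $Ce^{-c\NN(E)}$, but we prove only the stretched exponential.
\end{rem}

\section{Properties of the subordination equations}\label{s:det}

\subsection{The free logarithmic determinant}
A matrix $Z$ is \emph{accretive} if $\Re Z$ is positive definite. We then define $\log\det Z$ as the sum of the principal logarithms of the eigenvalues; it is holomorphic in $Z$. Diagonal blocks and Schur complements of $Z$ are accretive. Schur's determinant formula holds for these logarithms, by continuity along the segment from $I$ to $Z$. Applying it to the block $u^\perp$, for a unit vector $u$, we get
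\begin{equation}\label{rankone}
|\Im\log\det(Z+wuu^*)-\Im\log\det Z|\le\pi
\end{equation}
whenever both matrices are accretive. We also use the Schwarz lemma in the form
\begin{equation}\label{schwarz}
|f(s)-f(0)|\le4|s|\Re f(0),\qquad |s|\le1/2,
\end{equation}
for holomorphic maps $f$ from the unit disc to $\HH$.

\begin{lem}\label{l:crit}
Let $\nu_1,\nu_2$ be finitely supported positive measures on $\HH$ of equal mass $n>0$, and let
\begin{equation}\label{Lform}
L(w_1,w_2)=\mathrm{const}+\int\log(p+w_2)\,\dd\nu_1(p)+\int\log(w_1+p)\,\dd\nu_2(p)-n\log(w_1+w_2).
\end{equation}
Then $L$ has exactly one critical point $(x,y)\in\HH^2$. Write $\cv L=L(x,y)$. If $\widetilde L$ is another function of this form, possibly with a different mass, then
\begin{equation}\label{lip}
|\Im(\cv L-\cv\widetilde L)|\le\sup_{\HH^2}|\Im(L-\widetilde L)|.
\end{equation}
\end{lem}

\begin{proof}
Define $f_j$ by $n/(f_j(w)+w)=\int(p+w)^{-1}\dd\nu_j(p)$. Then
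\begin{equation}\label{grad}
\partial_1L=\frac n{w_1+f_2(w_1)}-\frac n{w_1+w_2},\qquad
\partial_2L=\frac n{f_1(w_2)+w_2}-\frac n{w_1+w_2},
\end{equation}
so the critical points are the solutions of $x=f_1(y)$, $y=f_2(x)$. Take a closed disc in $\HH$ containing both supports. Its image under $p\mapsto1/(p+w)$ is convex, so $f_1$ and $f_2$ map $\HH$ into this disc. By Brouwer's theorem $f_1\circ f_2$ has a fixed point. By the Schwarz lemma it is unique, and the derivative there has modulus less than one. The implicit function theorem then shows that the critical point of $L_s=(1-s)L+s\widetilde L$ is smooth in $s\in[0,1]$. The derivative of $\cv L_s$ is the value of $\widetilde L-L$ at this point, which gives \eqref{lip}.
\end{proof}

Inequality \eqref{lip} is a version of the continuity of free convolution in the Kolmogorov distance \cite{BV}.

A \emph{system} of size $N$ is a pair $(X,Y)$ of accretive $N\times N$ matrices with $Y$ diagonal. We attach to it
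\begin{gather*}
L(w_1,w_2)=\log\det(X+w_2)+\log\det(w_1+Y)-N\log(w_1+w_2),\\
\Phi=\cv L,\qquad \xi=\log\det(X+UYU^*)-\Phi .
\end{gather*}
The critical point is determined by $\tr(X+y)^{-1}=\tr(x+Y)^{-1}=1/(x+y)$. As in the proof above, it depends holomorphically on $(X,Y)$, and first derivatives of $\Phi$ may be computed with $(x,y)$ frozen.

For $z\in\C^+$, \eqref{sub} shows that
\begin{equation}\label{model}
X=\ii(A-z/2),\quad Y=\ii(B-z/2),\qquad x=\ii(z/2-\omega_A),\quad y=\ii(z/2-\omega_B)
\end{equation}
is a system together with its critical point. For this system,
\begin{equation}\label{xiz}
\xi(z)=N\int\log(\ii(\lambda-z))\,\dd(\mu_H-\mu)(\lambda),
\end{equation}
because both sides have derivative $N(m-\tr G)$ and tend to zero as $z\to\ii\infty$.

We call $(X,Y)$ a \emph{negative system} if $(-X,-Y)$ is a system. It inherits $\xi$ from $(-X,-Y)$, and its point $(x,y)$ is minus the critical point of $(-X,-Y)$. For $\Im z<0$, \eqref{model} is a negative system, and $\xi(z)=\overline{\xi(\bar z)}$. Negative systems are needed only for Theorem~\ref{t:sep}.

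\subsection{Centered variables}
Given a system, put
\begin{gather*}
\ell=\Big(\frac{\Re y}{\Re x}\Big)^{1/2},\qquad \sigma=\frac{2(\Re x\Re y)^{1/2}}{|x+y|}\in(0,1],\qquad \kappa=\frac{y-\bar x}{2\ell\Re x},\\
S=\ell(X-x)(X+y)^{-1},\qquad \chi(Z)=\ell^{-1}(Z-y)(x+Z)^{-1},\qquad T=\chi(Y).
\end{gather*}
The quantities $\ell,\sigma,\kappa,S,T$ do not change when $X,Y,x,y$ change sign, so they are defined for negative systems too. The critical point equations say that $\tr S=\tr T=0$. A direct computation gives
\[
|\kappa|^2=\sigma^{-2}-1,\qquad \chi(Z)+\kappa=\frac{x+y}{2\ell\Re x}(Z-\bar x)(Z+x)^{-1}.
\]
Hence $\chi$ maps the accretive matrices onto the ball $\mathcal B=\{\TT:\|\TT+\kappa\|<1/\sigma\}$. This ball is convex and contains all scalars of modulus less than $\sigma/2$. The identity
\[
(X+y)(1-S\chi(Z))(x+Z)=(x+y)(X+Z)
\]
shows that $\det(1-S\TT)\ne0$ on $\mathcal B$. Let $\Xi(\TT)=\log\det(1-S\TT)$ be the branch on $\mathcal B$ with $\Xi(0)=0$. Then
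\begin{equation}\label{Xi}
\Xi(\chi(Z))=\log\det(X+Z)-\log\det(X+y)-\log\det(x+Z)+N\log(x+y).
\end{equation}
In particular, $\xi=\Xi(UTU^*)$.

\subsection{Comparable systems}
Consider two systems of size $N$, possibly negative, labeled by $1$ and $2$. For $i,j\in\{1,2\}$ set
\begin{gather}
\kappa_{ij}=\frac{y_j-\bar x_i}{\ell_j(\bar x_i+x_j)},\qquad b_{ij}=\frac{\bar y_i+y_j}{\ell_i\ell_j(\bar x_i+x_j)},\qquad Q_{ij}=\tr(S_i^*S_j)\tr(T_i^*T_j),\notag\\
\Gamma_{ij}=1+\kappa_{ij}S_j+\bar\kappa_{ji}S_i^*-b_{ij}S_i^*S_j,\qquad
\Lambda_{ij}=b_{ij}-\kappa_{ij}T_i^*-\bar\kappa_{ji}T_j-T_i^*T_j.\label{GL}
\end{gather}
We have $(x+y)(X+y)^{-1}=1-S/\ell$ and $(x+y)X(X+y)^{-1}=x+yS/\ell$. With the analogous formulas for $Y$, this gives
\begin{equation}\label{ward}
\begin{aligned}
\Gamma_{ij}&=\frac{(\bar x_i+\bar y_i)(x_j+y_j)}{\bar x_i+x_j}\,(X_i^*+\bar y_i)^{-1}(X_i^*+X_j)(X_j+y_j)^{-1},\\
\Lambda_{ij}&=\frac{(\bar x_i+\bar y_i)(x_j+y_j)}{\ell_i\ell_j(\bar x_i+x_j)}\,(\bar x_i+Y_i^*)^{-1}(Y_i^*+Y_j)(x_j+Y_j)^{-1}.
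\end{aligned}
\end{equation}
Take $i=j$ and drop the indices. Then $b=1$, and $\Gamma,\Lambda$ are positive definite. Taking traces in \eqref{GL} yields $\tr S^*S<1$ and $\tr T^*T=1-\tr\Lambda<1$. Therefore
\begin{equation}\label{M}
M:=N\sigma^2(1-Q)\ge\sigma^2\Tr\Lambda,\qquad \sigma^2\Lambda=\frac{4\Re x\,\Re Y}{|x+Y|^2}.
\end{equation}
The number $M$ will be our large parameter. For the system \eqref{model} we shall see that $M\ge N\eta\Im m$.

\begin{defn}
Two systems are \emph{comparable} if the following hold.
\begin{itemize}
\item[(a)] For all vectors $p,\tilde p$ we have $|p^*(X_1^*+X_2)\tilde p|^2\le20\,|p^*(\Re X_1)p|\,|\tilde p^*(\Re X_2)\tilde p|$, and the same is true for $Y$.
\item[(b)] The numbers $|\bar x_i+x_j|$, $i,j\in\{1,2\}$, are within a factor $20$ of each other. So are the numbers $|\bar y_i+y_j|$.
\item[(c)] The numbers $|1-Q_{ij}|$ are within a factor $20$ of each other.
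\end{itemize}
In this case we put
\begin{equation}\label{n0}
n_0=N(1-Q_{11}),\qquad \varsigma=\frac{|Q_{11}-Q_{12}|+|Q_{22}-Q_{12}|}{1-Q_{11}}\le C .
\end{equation}
\end{defn}

Condition (b) implies $\ell_1\sim\ell_2$, $|x_1+y_1|\sim|x_2+y_2|$ and $|y_j-\bar x_i|\le C|x_1+y_1|$. Comparable systems therefore satisfy
\begin{equation}\label{sizes}
\sigma_1\sim\sigma_2,\qquad b_{ij}\sim1,\qquad |\kappa_{ij}|+\|T_i\|\le C/\sigma_1 .
\end{equation}
From (a) and \eqref{ward} we get
\begin{equation}\label{dom}
|p^*\Gamma_{ij}\tilde p|^2\le C\,(p^*\Gamma_{ii}p)(\tilde p^*\Gamma_{jj}\tilde p),
\end{equation}
and the same inequality for $\Lambda$. Since $\Tr\Lambda_{ii}\le N(1-Q_{ii})$, condition (c) then gives
\begin{equation}\label{Lam1}
\|\Lambda_{ij}\|_1\le Cn_0 .
\end{equation}

\begin{lem}\label{l:family}
Let $(X(s),Y(s))$, $|s|<1$, be a holomorphic family of systems. For $|s|\le1/2$, the systems at $0$ and at $s$ are comparable.
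\end{lem}

\begin{proof}
The Herglotz representation provides a positive matrix-valued measure $\Sigma$ on the unit circle with
\[
\Re X(s)=\int\frac{1-|s|^2}{|\zeta-s|^2}\,\dd\Sigma(\zeta),\qquad X(0)^*+X(s)=\int\frac{2\zeta}{\zeta-s}\,\dd\Sigma(\zeta).
\]
Cauchy--Schwarz gives (a) with the constant $16/3$. Condition (b) follows from Harnack's inequality and \eqref{schwarz}, applied to $x(s)$ and $y(s)$. For (c), fix $i$ and let $f(s)=1-\tr(S_i^*S(s))\tr(T_i^*T(s))$. This function is holomorphic, since the factors $\ell(s)$ cancel, and it takes values in $\HH$. By \eqref{schwarz} for $f$ and $1/f$, the numbers $|f(0)|$ and $|f(s)|$ are within a factor $3$ of each other.
\end{proof}

\section{Structure of the proof}\label{s:structure}

\subsection{Revealing the eigenvectors}
Let $u_1,\dots,u_N$ be the columns of a Haar matrix and let $\pi$ be an independent uniform permutation. For a diagonal matrix $Z$, write $Z^{(l)}$ for its $\pi(l)$-th diagonal entry. We realize $U$ by placing $u_l$ in column $\pi(l)$, so that $UZU^*=\sum_lZ^{(l)}u_lu_l^*$. Let $\FF_k$ be generated by $u_l,\pi(l)$ for $l\le k$, and let $P_k$ be the projection onto $\{u_1,\dots,u_k\}^\perp$. At time $k$ we always write
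\[
n=N-k .
\]
Given $\FF_k$, the vector $u_{k+1}$ is uniform on the real or complex unit sphere of the range of $P_k$. The index $\pi(k+1)$ is independent of it and uniform among the $n$ unused indices.

We use two processes. The first one solves the subordination equations anew at every step. For a system and $k<N$, let
\[
L_k(w_1,w_2)=\log\det\Big(X+\sum_{l\le k}Y^{(l)}u_lu_l^*+w_2P_k\Big)+\sum_{l>k}\log(w_1+Y^{(l)})-n\log(w_1+w_2).
\]
Let $X^{[k]}$ be the Schur complement of $X+\sum_{l\le k}Y^{(l)}u_lu_l^*$ on the range of $P_k$, and let $Y^{[k]}$ be the diagonal matrix of the unused entries of $Y$. Up to an $\FF_k$-measurable constant, $L_k$ is the function $L$ of the system $(X^{[k]},Y^{[k]})$. We put $\Phi_k=\cv L_k$. A system of size one has $\xi=0$, so $\xi=\Phi_{N-1}-\Phi_0$.

\begin{lem}\label{l:exact}
\begin{itemize}
\item[(i)] Given $\FF_k$, the process $(\Phi_{k+l}-\Phi_k)_l$ is the process $(\Phi_l-\Phi_0)_l$ of the system $(X^{[k]},Y^{[k]})$. This system depends holomorphically on $(X,Y)$.
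\item[(ii)] $|\Im(\Phi_{k+1}-\Phi_k)|\le2\pi$.
\item[(iii)] Changing $K$ entries of $Y$ within $\HH$ changes each $\Im\Phi_k$ by at most $\pi K$.
\item[(iv)] For every integer $1\le K\le N$ there is $w\in\HH$ such that, after the first $K$ entries of $Y$ are replaced by $w$, the new system satisfies $w=\bar x$ and $M\ge K$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is Schur's formula. Parts (ii) and (iii) follow from \eqref{rankone} and \eqref{lip}. For (iv), let $x(w)$ be the first coordinate of the new critical point. It lies in a fixed closed disc in $\HH$ containing the spectrum of $X$. By Brouwer's theorem, $w\mapsto\overline{x(w)}$ has a fixed point. Each entry equal to $\bar x$ contributes $1$ to $\sigma^2\Tr\Lambda$ in \eqref{M}.
\end{proof}

The second process keeps the centered variables of time zero. For $k<N$ let
\[
\beta^{[k]}=\frac1n\sum_{l>k}T^{(l)},\qquad
\TT^{[k]}=\E[UTU^*\,|\,\FF_k]=\sum_{l\le k}T^{(l)}u_lu_l^*+\beta^{[k]}P_k\in\mathcal B .
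\]
Set $\Xi^{[k]}=\Xi(\TT^{[k]})$, so that $\Xi^{[0]}=0$ and $\Xi^{[N-1]}=\xi$. Let $S^{[k]}$ be the compression of $S(1-\TT^{[k]}S)^{-1}$ to the range of $P_k$.

When the time $k$ is fixed we drop the superscript $[k]$. A prime then indicates time $k+1$, and $\dd Z=Z'-Z$. All operators act on the range of $P_k$, and we write $u=u_{k+1}$ and $P'=1-uu^*$. The objects $x,y,\sigma,\kappa_{ij},b_{ij},T,\Lambda_{ij},n_0,\varsigma$ keep their initial values. For two systems we define, at time $k$,
\begin{equation}\label{Gk}
\begin{gathered}
\hat b_{ij}=b_{ij}-\kappa_{ij}\bar\beta_i-\bar\kappa_{ji}\beta_j-\bar\beta_i\beta_j,\qquad
\Gamma_{ij}=1+(\kappa_{ij}+\beta_j)S_j+(\bar\kappa_{ji}+\bar\beta_i)S_i^*-\hat b_{ij}S_i^*S_j,\\
q_{ij}=\tr S_i^*S_j,\qquad \tau_{ij}=\frac1n\sum_{l>k}\overline{(T_i^{(l)}-\beta_i)}(T_j^{(l)}-\beta_j),\qquad Q_{ij}=q_{ij}\tau_{ij}.
\end{gathered}
\end{equation}
At time zero this agrees with Section~\ref{s:det}.

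\begin{lem}\label{l:alg}
Let $n\ge2$, and put $t=\frac n{n-1}(T^{(k+1)}-\beta)$, $R=(1+tS/n)^{-1}$, $W=SR$ and $g=u^*Wu$. Then $\dd\beta=-t/n$, $\dd\TT=t(uu^*-1/n)$, and
\begin{equation}\label{J}
S'=P'SJP',\qquad J:=(1-\dd\TT\,S)^{-1}=R\Big(1+\frac t{1-tg}uu^*W\Big).
\end{equation}
If $\|tS/n\|<1$ and $|tg|<1$, then, with principal logarithms,
\begin{equation}\label{dXi}
\dd\Xi=\Tr\log(1+tS/n)+\log(1-tg).
\end{equation}
For two systems,
\begin{equation}\label{Gstep}
\Gamma_{ij}'=P'\big(J_i^*\Gamma_{ij}J_j+\Lambda_{ij}^{(k+1)}J_i^*S_i^*uu^*S_jJ_j\big)P' .
\end{equation}
Hence $\Gamma_{ii}\ge0$ at all times, and for comparable systems \eqref{dom} holds at all times with one constant.
\end{lem}

\begin{proof}
The formulas for $\dd\beta$ and $\dd\TT$ follow from $n\beta=T^{(k+1)}+(n-1)\beta'$. Move from $\TT$ to $\TT-tP_k/n$ and then to $\TT'$ along straight segments. This path stays in $\mathcal B$, so all inverses exist. The resolvent identity and the rank-one inversion formula give \eqref{J} and \eqref{dXi}.

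For \eqref{Gstep}, consider the sesquilinear form on pairs of vectors
\[
\mathfrak h\big((p,v),(\tilde p,\tilde v)\big)=p^*\tilde p+\kappa_{ij}p^*\tilde v+\bar\kappa_{ji}v^*\tilde p-b_{ij}v^*\tilde v .
\]
Its value on the pairs $((1+\beta S)w,Sw)$, taken for system $i$ on the left and system $j$ on the right, is $w_i^*\Gamma_{ij}w_j$. Choose $w=Jp$ with $p\perp u$, and let $v=SJp$. Then $w=p+\dd\TT\,v$, and so
\[
(1+\beta S)w=(1+\beta'S')p+T^{(k+1)}(u^*v)u,\qquad v=S'p+(u^*v)u .
\]
The components orthogonal to $u$ contribute $p_i^*\Gamma_{ij}'p_j$ to $\mathfrak h$. By \eqref{GL}, the components along $u$ contribute $-\Lambda_{ij}^{(k+1)}\overline{u^*v_i}\,u^*v_j$. This proves \eqref{Gstep}. The last assertion follows by induction and Cauchy--Schwarz.
\end{proof}

\subsection{Outline of the argument}
To leading order $\dd\Xi=-t(u^*Su-\tr S)$, a martingale increment with variance of order $Q/n$. For two comparable systems, the increment of $\Xi_1-\Xi_2$ has variance of order $(Q_{11}+Q_{22}-2\Re Q_{12})/n$. We use \eqref{Gstep} to show that $n(1-Q_{ij})$ follows a Riccati equation. It implies that $1-Q_{ij}$ is of order $n_0/n$ for $n\gg n_0$, and that $Q_{ij}$ is small for $n\ll n_0$. The variances therefore have a bounded sum, however many dyadic scales lie between $n_0$ and $N$.

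The expansions are carried out in Section~\ref{s:step}, with small parameter $(n\sigma^2)^{-1/2}$. They require a bound on $\Tr S^{[k]}$, the defect of the subordination equation. This is a derivative of $\xi$ for another system with a larger value of $M$, and we control it by induction in Section~\ref{s:weak}. The final steps of the process, where $Q$ is small, are treated in Appendix~\ref{a:end}.

By Lemma~\ref{l:exact}, we can make $M$ a large constant at a bounded cost. So $\Im(\xi(s)-\xi(0))$ is tight, uniformly over all holomorphic families. In Section~\ref{s:strong} the Markov property turns this into an exponential tail, and differentiation in $s$ gives the local law. In Section~\ref{s:rig}, each halving of $n$ is shown to change $\Im\Phi_k$ by $O(1)$, which gives Theorem~\ref{t:rate}. In a gap of $\mu$ the parameter $\varsigma$ is small, and this gives Theorem~\ref{t:sep}.

\section{One-step estimates}\label{s:step}

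Fix two comparable systems and a real number $K$ with $K_0\le K\le M_1$. Here $M_1$ is the number \eqref{M} of system $1$, and $K_0$ is a large absolute constant. Put
\[
a=\frac1{100},\qquad \sigma_0=\Big(\frac K{n_0}\Big)^{1/2}\le\sigma_1,\qquad n_1=\lceil K^{-a}n_0\rceil,\qquad \eps=\frac1{\sigma_0\sqrt n}=\Big(\frac{n_0}{Kn}\Big)^{1/2}.
\]
For $n\ge n_1$ we have $n^{-1/2}\le\eps\le K^{-(1-a)/2}$. At time $k$ define
\[
r_i=\sigma_0\Tr S_i,\qquad e_{ij}=\tr\Gamma_{ij},\qquad f_{ij}=\frac1{nb_{ij}}\sum_{l>k}\Lambda_{ij}^{(l)},\qquad V_{ij}=n\big(1-(1-e_{ij})(1-f_{ij})\big).
\]
At time zero, $\beta_i=r_i=0$ and $V_{ij}=N(1-Q_{ij})$.

Let $\E_k$ be the expectation given $\FF_k$. For an $\FF_{k+1}$-measurable variable $Z$ we write $Z=\OO(\delta)$ if
\[
n|\E_kZ|\le C\delta\qquad\text{and}\qquad (n\E_k|Z|^p)^{1/p}\le Cp^C\delta\quad\text{for all }p\ge2 .
\]
By Cauchy--Schwarz, $\OO(\delta)\OO(\delta')=\OO(\delta\delta')$. We call the step from $k$ to $k+1$ \emph{good} if $|t_ig_i|\le1/2$ for $i=1,2$.

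\begin{pro}\label{p:step}
Suppose that at time $k$ we have $n\ge n_1$ and, for all $i,j$,
\begin{equation}\label{apriori}
|\beta_i|\le\sigma_0\eps^{1/2},\qquad |r_i|\le\eps^{-1/2},\qquad |V_{ij}|\le21n_0 .
\end{equation}
Then
\begin{equation}\label{QV}
Q_{ij}=1-V_{ij}/n+O(\eps^{1/2}).
\end{equation}
Given $\FF_k$, the step is good with probability at least $1-n^{-1}\exp(-\eps^{-c})$. If it is good, then
\begin{align}
\dd\beta_i&=\OO(\sigma_0\eps),& \dd r_i&=\upsilon_ir_i/n+\OO(1),\label{e:r}\\
\dd\Xi_i&=\OO(1),& \dd\Xi_1-\dd\Xi_2&=\OO(v+\eps^{1/2}),\label{e:Xi}\\
\dd V_{ij}&=-V_{ij}^2/n^2+\OO(\eps^{1/2}n_0),&&\label{e:V}
\end{align}
where $|\upsilon_i|\le3$ and $v^2=Q_{11}+Q_{22}-2\Re Q_{12}$.
\end{pro}

\begin{proof}
\emph{Step 1: A priori bounds.} By \eqref{sizes} and the bound on $\beta$, we have $\hat b_{ij}=b_{ij}+O(\eps^{1/2})$. Since $\Gamma_{ii}\ge0$, \eqref{Gk} gives
\begin{equation}\label{Sbound}
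\|S_i\|\le C/\sigma_0,\qquad \hat b_{ii}q_{ii}\le1+C\eps^2|r_i| .
\end{equation}
Note that \eqref{Sbound} uses only the hypothesis on $\beta$. Averaging \eqref{GL} over the unused entries gives $\tau_{ij}=\hat b_{ij}-b_{ij}f_{ij}$, so $\tau_{ii}\le\hat b_{ii}$. Thus $q,\tau,e,f$ are bounded, $Q_{ii}\le1+C\eps$, and
\begin{equation}\label{qe}
b_{ij}q_{ij}=1-e_{ij}+O(\eps^{1/2}),\qquad \tau_{ij}/b_{ij}=1-f_{ij}+O(\eps^{1/2}).
\end{equation}
This proves \eqref{QV}. From $V=\Tr\Gamma+(1-e)nf$ and \eqref{Lam1} we get $\Tr\Gamma_{ii}\le Cn_0$. Then \eqref{dom} yields $\|\Gamma_{ij}\|_1\le Cn_0$.

Let $\theta=(1+|t_1|+|t_2|)/\sqrt n$. We have
\[
\E_kt_i=0,\qquad n^{-1/2}\le\theta\le C\eps,\qquad \E_k\theta^2\le C/n,\qquad \|t_iS_i/n\|+|\Lambda_{ij}^{(k+1)}|/n\le C\theta\eps .
\]
In this proof, $Z\prec w$ or $Z=O_\prec(w)$ means that the $L^p$ norm of $Z$ with respect to $u$ alone is at most $Cp^Cw$, for all $p\ge1$. Such bounds can be multiplied. The preceding display and \eqref{Lam1} give three rules:
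\begin{equation}\label{rules}
Z\prec\theta\delta\ \Rightarrow\ Z-\E_kZ=\OO(\delta);\qquad
Z\prec\theta^2\delta\ \Rightarrow\ Z=\OO(\delta);\qquad
Z\prec|\Lambda_{ij}^{(k+1)}|\delta\ \Rightarrow\ Z=\OO(\delta n_0).
\end{equation}
Write $\la Z\ra=u^*Zu-\tr Z$. For a matrix $Z$ independent of $u$, Lemma~\ref{l:sphere} gives $\la Z\ra\prec\|Z\|_2/n$ and $u^*Zu\prec\|Z\|_1/n$.

Drop the index of the system, and put $\rho=\tr S$ and $s=\tr S^2$. Then $|\rho|\le(\eps/n)^{1/2}$, $|s|\le q$ and $\|S\|_2\le C\sqrt n$. From $W=S-tS^2/n+t^2S^2W/n^2$ we obtain
\begin{equation}\label{g}
g=\rho+\la S\ra-ts/n+O_\prec(\theta\eps n^{-1/2}).
\end{equation}
In particular $g\prec n^{-1/2}$ and $tg\prec\theta$. The probability of a bad step is therefore at most $n^{-1}(Cp^C)^p\eps^{p-2}$, and we take for $p$ a small power of $1/\eps$. Below we expand $(1-tg)^{-1}$ and $\log(1-tg)$ in powers of $tg$. The Taylor remainders are defined to be zero if the step is bad. All error variables are then defined everywhere, and the identities hold on good steps.

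\emph{Step 2: The determinant.} By \eqref{g}, $tg=\la tS\ra+O_\prec(\theta\eps^{1/2})$. Hence
\begin{align*}
\Tr\log(1+tS/n)&=t\rho-\frac{t^2s}{2n}+O(\theta^3\eps),\\
\log(1-tg)&=-t\rho-\la tS\ra+\frac{t^2s}n-\frac12\la tS\ra^2+O_\prec(\theta^2\eps^{1/2}).
\end{align*}
So \eqref{dXi} becomes
\[
\dd\Xi=-\la tS\ra+\frac{\tr(tS)^2}{2n}-\frac12\la tS\ra^2+O_\prec(\theta^2\eps^{1/2}),
\]
which is $\OO(1)$. Let $w=\|t_1S_1-t_2S_2\|_2/n$. Subtracting the expansions for the two systems gives
\[
\dd\Xi_1-\dd\Xi_2=-\la t_1S_1-t_2S_2\ra+O_\prec(\theta w)+\OO(\eps^{1/2}).
\]
The first term is centered and $O_\prec(w)$. We have $w\le C\eps$, $n\E_kw^2=(\frac n{n-1})^2v^2$ and $n\E_k\theta w\le Cv$. This proves \eqref{e:Xi}.

\emph{Step 3: The traces.} The increment $\dd\beta=-t/n$ is centered and bounded by $\sigma_0\theta\eps$. For $r$, \eqref{J} gives
\[
\dd r=\sigma_0\Tr(W-S)+\sigma_0\,\frac{t\,u^*W^2u-g}{1-tg}.
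\]
Using $\sigma_0|t|+\sigma_0\|S\|\le C$, we find
\[
\sigma_0\Tr(W-S)=-\sigma_0ts+O(\theta^2),\qquad \sigma_0t\,u^*W^2u=\sigma_0ts+\sigma_0t\la S^2\ra+O_\prec(\theta^2),
\]
where $\sigma_0t\la S^2\ra\prec\theta$. Insert $(1-tg)^{-1}=1+tg+O_\prec(\theta^2)$ and then \eqref{g}. The terms $\pm\sigma_0ts$ cancel, leaving
\[
\dd r=\sigma_0t\la S^2\ra+\sigma_0(t^2s-1)\la S\ra+(t^2s-1)\frac rn+O_\prec(\theta^2).
\]
The first three terms are $O_\prec(\theta)$, and the first two are centered. The third has mean $\upsilon r/n$ with $|\upsilon|\le1+(\frac n{n-1})^2Q\le3$. This proves \eqref{e:r}.

\emph{Step 4: The Riccati equation.} Fix $i,j$ and omit the double index. Put $\phi=\Lambda^{(k+1)}$, $\widetilde\Gamma=R_i^*\Gamma R_j$ and $p_i=P'W_i^*u$. Then $\|\widetilde\Gamma-\Gamma\|_1\le C\theta\eps n_0$. By \eqref{J} and \eqref{Gstep},
\begin{equation}\label{five}
\Tr\Gamma'=\Tr\widetilde\Gamma-u^*\widetilde\Gamma u+\frac{t_j\,p_j^*\widetilde\Gamma u}{1-t_jg_j}+\frac{\bar t_i\,u^*\widetilde\Gamma p_i}{1-\bar t_i\bar g_i}
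+\frac{p_j^*p_i\,(\bar t_it_j\,u^*\widetilde\Gamma u+\phi)}{(1-\bar t_i\bar g_i)(1-t_jg_j)} .
\end{equation}
Use $1/n\le\theta\eps$ and $p_j^*=u^*W_j-g_ju^*$. Up to errors $O_\prec(\theta^2\eps n_0)$, the first four terms are
\[
\Tr\Gamma-\frac{t_j}n\Tr\Gamma S_j-\frac{\bar t_i}n\Tr S_i^*\Gamma,\qquad -e-\la\Gamma\ra,\qquad t_j\,u^*S_j\Gamma u,\qquad \bar t_i\,u^*\Gamma S_i^*u .
\]
Apart from $\Tr\Gamma$ and $-e$, each summand here is centered and $O_\prec(\theta\eps n_0)$. For the fifth term, note that
\[
p_j^*p_i=\tr W_jW_i^*+\la W_jW_i^*\ra-g_j\bar g_i=q+O_\prec(\eps).
\]
That term is therefore
\[
q\,\bar t_it_j\,u^*\Gamma u+q\phi+O_\prec(\theta^2\eps n_0)+O_\prec(\eps|\phi|).
\]
Its first summand is $O_\prec(\theta\eps n_0)$ and has mean $(\frac n{n-1})^2Qe=Qe+O(n_0/n^2)$. By \eqref{rules}, \eqref{five} reduces to
\begin{equation}\label{dG}
\dd\Tr\Gamma=-(1-Q)e+q\phi+\OO(\eps n_0).
\end{equation}
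In particular $\dd\Tr\Gamma=\OO(n_0)$.

Next, $\dd(nf)=-\phi/b$ and $\E_k\phi=bf$, so $\dd f=(f-\phi/b)/(n-1)=\OO(\eps)$. Since $V=(1-f)\Tr\Gamma+nf$, we get from \eqref{dG}, \eqref{QV} and \eqref{qe} that
\begin{align*}
\dd V&=(1-f)\,\dd\Tr\Gamma-\phi/b-(\Tr\Gamma+\dd\Tr\Gamma)\,\dd f\\
&=-(1-f)(1-Q)e+\big((1-f)bq-1\big)\phi/b+\OO(\eps n_0)\\
&=-\frac Vn\big((1-f)e+\phi/b\big)+\OO(\eps^{1/2}n_0).
\end{align*}
Replacing $\phi/b$ by $f$ costs $\frac{n-1}nV\,\dd f=\OO(\eps n_0)$. As $(1-f)e+f=V/n$, this proves \eqref{e:V}.
\end{proof}

\section{Weak local law}\label{s:weak}

We now sum the one-step estimates. Put $\alpha=1/500$.

\begin{thm}\label{t:weak}
There are absolute constants $c_0,K_0>0$ such that, for any two comparable systems with $M_1\ge K\ge K_0$,
\[
\P\big(|\xi_1-\xi_2|>K^\alpha\sqrt\varsigma+K^{-\alpha}\big)\le\exp(-K^{c_0}).
\]
\end{thm}

\begin{proof}
Fix $N$. The statement is empty for $K>N$, because $M_1\le N$. By downward induction we may assume it for all $K'\ge2K$ and all comparable systems of size $N$. The constants $c,C$ below do not depend on $c_0$ or $K_0$.

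Let $k_1=N-n_1$. Divide the times $k<k_1$ into \emph{blocks} $\{N2^{-l-1}<n\le N2^{-l}\}$, $l\ge0$. A \emph{checkpoint} is either the time $0$, or the first time of a block if $\eps^{-2}\ge K^{1+a}$ at that time.

\emph{Step 1: The defect at a checkpoint.} Let $k>0$ be a checkpoint. We claim that
\begin{equation}\label{check}
\P\big(|\beta_i|\le\sigma_0\eps^{1/2},\ |r_i|>C\eps^{-2\alpha}\big)\le2\eps^{-1}\exp\big(-(c\eps^{-2})^{c_0}\big).
\end{equation}
This concerns one system, which we may assume is not negative, and we drop its index. Condition on a permutation $\pi$ for which the bound on $\beta$ holds. The vectors $u_l$ are still the columns of a Haar matrix. For $|w|<\sigma/4$ let $\hat y(w)=\chi^{-1}(\beta+w)\in\HH$, and consider the system formed by $X$ and
\[
\widehat Y(w)=\operatorname{diag}\big(Y^{(1)},\dots,Y^{(k)},\hat y(w),\dots,\hat y(w)\big).
\]
Denote its objects by $\widehat L_w$, $\hat x(w)$, $\hat\xi(w)$. Since $\tr\chi(\widehat Y(0))=0$, its critical point at $w=0$ is $(x,y)$. By \eqref{M}, its parameter $M$ at $w=0$ is at least $n\sigma^2\hat b\ge K':=c\eps^{-2}$, and $K'\ge2K$.

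Put $\psi(w)=\cv\widehat L_w-\widehat L_w(x,y)$. Then $\psi(0)=0$, and \eqref{Xi} gives
\[
\hat\xi(w)-\hat\xi(0)=\log\det(1-wS^{[k]})-\psi(w).
\]
We have $|\partial_w\hat y|=\sigma|x+\hat y|^2/(2\Re x)$. By \eqref{schwarz}, $|\hat x(w)-x|\le C|w|\Re x/\sigma$ for $|w|\le\sigma/8$. Hence, for $|w|\le c\sigma$,
\[
|\partial_w\psi|=n|\partial_w\hat y|\,\Big|\frac1{\hat x+\hat y}-\frac1{x+\hat y}\Big|\le Cn|w| .
\]
Let $h(s)=\hat\xi(c_1\sigma_0s)-\hat\xi(0)$, where $c_1$ is a small absolute constant. By the last bound and \eqref{Sbound},
\[
\partial_sh(0)=-c_1r,\qquad \sup_{|s|<1}|h(s)|\le C(\eps^{-2}+|r|).
\]
Let $\zeta$ run over the roots of unity of order $\lceil1/\eps\rceil$. The average of $2\zeta^{-1}h(\zeta/2)$ differs from $\partial_sh(0)$ by at most $C2^{-1/\eps}\sup|h|$. Therefore $|r|\le C\max_\zeta|h(\zeta/2)|+1$. By Lemma~\ref{l:family} and the induction hypothesis, $|h(\zeta/2)|\le C(K')^\alpha$ except with probability $\exp(-(K')^{c_0})$. This proves \eqref{check}.

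\emph{Step 2: The stopping time.} Define the deterministic numbers $\widehat V_{ij}$ at time $k$ by
\[
\frac1{\widehat V_{ij}}=\frac1{V_{ij}^{[0]}}+\frac1n-\frac1N,\qquad\text{that is,}\qquad
1-\frac{\widehat V_{ij}}n=\frac{nQ_{ij}^{[0]}}{N-(N-n)Q_{ij}^{[0]}} .
\]
Since $|Q_{ij}^{[0]}|<1$, we have $\Re V_{ij}^{[0]}>0$ and $|\widehat V_{ij}|\le\min(2n,20n_0)$. Moreover,
\begin{equation}\label{dVhat}
\dd\widehat V=-\frac{\widehat V\,\widehat V'}{n(n-1)}=-\frac{\widehat V^2}{n^2}+O\Big(\frac{n_0}{n^2}\Big).
\end{equation}
Call a time \emph{regular} if, for all $i,j$,
\[
|\beta_i|\le\sigma_0\eps^{1/2},\qquad |r_i|\le\eps^{-1/2},\qquad |V_{ij}-\widehat V_{ij}|\le K^{-1/10}n_0 .
\]
Time zero is regular, and regularity implies \eqref{apriori}. The difference $1/\widehat V_{ii}-1/\widehat V_{12}$ is constant in time and is $O(\varsigma/n_0)$. So at a regular time, \eqref{QV} gives
\begin{equation}\label{v}
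v^2\le C\Big(\min\Big(\frac n{n_0},\frac{n_0}n\Big)\varsigma+\frac{n_0}nK^{-1/10}+\eps^{1/2}\Big).
\end{equation}
Let $k_*$ be the first time that is not regular, or is reached by a bad step, or equals $k_1$.

Consider any term $\OO(\delta)$ in \eqref{e:r}--\eqref{e:V}, with $v$ replaced by its deterministic bound from \eqref{v}, and multiply it by $\mathbf 1(k<k_*)$. Within a block, $n$, $\eps$ and $\delta$ vary by bounded factors. By Lemma~\ref{l:BR}, the maximal partial sum over the block has $L^p$ norm at most $Cp^C\delta$. It is thus at most $\eps^{-\alpha}\delta$, except with probability $C\exp(-\eps^{-c})$.

Let $\Omega$ be the event that all these bounds hold, that all steps up to time $k_*$ are good, and that no event in \eqref{check} occurs. The values of $\eps^{-2}$ on successive blocks are geometric and at least $K^{1-a}$. At checkpoints $k>0$ they are at least $K^{1+a}$. Choosing first $c_0$ small and then $K_0$ large, we obtain
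\[
\P(\Omega^c)\le\tfrac12\exp(-K^{c_0}).
\]

\emph{Step 3: On $\Omega$, the time $k_*$ is regular and hence equals $k_1$.} Let $n$ and $\eps$ refer to time $k_*$. Summing over the blocks gives $|\beta_i|\le C\sigma_0\eps^{1-\alpha}\le\sigma_0\eps^{1/2}$.

Let $\tilde n$ and $\tilde\eps$ refer to the last checkpoint before $k_*$. Then $\tilde n\le CK^{2a}n$. By \eqref{check}, \eqref{e:r} and the discrete Gronwall inequality,
\[
|r_i|\le C(\tilde n/n)^3\,\tilde\eps^{-2\alpha}\le K^{7a}\eps^{-2\alpha}\le\eps^{-1/2}.
\]

Finally, subtract \eqref{dVhat} from \eqref{e:V}. The error terms have partial sums at most $K^{-1/5}n_0$. Before $k_*$, the coefficient of $V-\widehat V$ has modulus $|V+\widehat V|/n^2\le\min(5/n,Cn_0/n^2)$. Its sum over all times is at most $5a\log K+C$. Hence
\[
|V_{ij}-\widehat V_{ij}|\le CK^{5a-1/5}n_0\le K^{-1/10}n_0 .
\]

\emph{Step 4: Conclusion.} On $\Omega$ we sum \eqref{e:Xi} over the blocks, using \eqref{v} and $\eps^{-\alpha}=(Kn/n_0)^{\alpha/2}$. All sums are geometric, and
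\[
|\Xi_1^{[k_1]}-\Xi_2^{[k_1]}|\le CK^{\alpha/2}\sqrt\varsigma+CK^{-1/25}.
\]
At time $k_1$ we have $0\le1-\widehat V_{ii}/n\le Cn_1/n_0$. By regularity and \eqref{QV}, it follows that
\[
\tau_{ii}\big(q_{ii}+n|\tr S_i|^2\big)=Q_{ii}+\tau_{ii}\eps^2|r_i|^2\le CK^{-a}.
\]
Lemma~\ref{l:end} now gives $|\xi_i-\Xi_i^{[k_1]}|\le CK^{-a/4}$, except with probability $\exp(-K^c)$. Since $a/4>\alpha$, the theorem follows for small $c_0$ and large $K_0$.
\end{proof}

The first block of this proof gives the following statement about a single system.

\begin{cor}\label{c:block}
Let a system have $M\ge K_0$, and let $k\le N/2$ and $t>0$. With probability at least $1-Ct^{-2}-\exp(-M^{c_0})$,
\[
|\Xi^{[k]}|+\sigma|\Tr S^{[k]}|\le t,\qquad \hat b^{[k]}\le2 .
\]
\end{cor}

\begin{proof}
Run the preceding proof with two equal systems and $K=M$, so that $\sigma_0=\sigma$. We have $n_1\le N/2$, and on $\Omega$ the time $k$ is regular. The first $k$ steps lie in one block. So the maximal partial sums of the terms $\OO(1)$ in \eqref{e:r} and \eqref{e:Xi} are bounded in $L^2$. Apply Gronwall's and Chebyshev's inequalities.
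\end{proof}

\section{Strong local law}\label{s:strong}

We now remove the hypothesis on $M$ and obtain the exponential tail.

\begin{thm}\label{t:strong}
For every holomorphic family of systems $(X(s),Y(s))$, $|s|<1$, we have $\E\exp(c|\partial_s\xi(0)|)\le2$.
\end{thm}

\begin{proof}
Fix $|s|=1/2$. We first show that, for every family of every size,
\begin{equation}\label{tight}
\P\big(|\Im(\xi(s)-\xi(0))|>C\big)\le1/4 .
\end{equation}
Let $K\ge K_0$ be a fixed integer with $\exp(-K^{c_0})\le1/4$. If $N<K$, then \eqref{tight} follows from Lemma~\ref{l:exact}(ii). Otherwise choose $w$ as in Lemma~\ref{l:exact}(iv) for the system at $0$, and replace the first $K$ entries of $Y$ by the constant $w$ throughout the family. This changes $\Im\xi(0)$ and $\Im\xi(s)$ by at most $2\pi K$ each. Lemma~\ref{l:family} and Theorem~\ref{t:weak} apply to the new family and give \eqref{tight}.

Let $Z_k=\Im(\Phi_k(s)-\Phi_k(0))$. Its increments are bounded by $4\pi$. By Lemma~\ref{l:exact}(i), \eqref{tight} applies conditionally on $\FF_k$ and gives $\P(|Z_{N-1}-Z_k|>C\,|\,\FF_k)\le1/4$. Lemma~\ref{l:JN} then yields
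\[
\E\exp\big(c|\Im(\xi(s)-\xi(0))|\big)\le2 .
\]
Since $\xi$ is holomorphic,
\[
\partial_s\xi(0)=4\ii\int_0^{2\pi}\Im\big(\xi(e^{\ii\varphi}/2)-\xi(0)\big)e^{-\ii\varphi}\,\frac{\dd\varphi}{2\pi}.
\]
Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{local}]
Take $X(s)=\ii(A-z/2)+s\eta D/2$ and $Y=\ii(B-z/2)$. These are accretive for $|s|<1$. By \eqref{model},
\[
\partial_s\xi(0)=\frac\eta2\Tr D\big((X+UYU^*)^{-1}-(X+y)^{-1}\big)=\frac{N\eta}{2\ii}\tr D\big(G(z)-(A-\omega_B(z))^{-1}\big).
\]
Apply Theorem~\ref{t:strong} and Markov's inequality.
\end{proof}

\section{Rigidity and exact separation}\label{s:rig}

\subsection{The counting function}
\begin{lem}\label{l:half}
For every system and every $k\le N/2$, we have $\P(|\Im(\Phi_k-\Phi_0)|>C)\le1/4$.
\end{lem}

\begin{proof}
Let $K$ be a large fixed integer; the constants $C$ in this proof do not depend on it. By Lemma~\ref{l:exact}, we may assume that $N\ge K$, that $K$ entries of $Y$ equal $\bar x$, and that $M\ge K$. The number $K'$ of these entries that are unused at time $k$ has mean at least $K/2$ and variance at most $K$. By Corollary~\ref{c:block}, with probability at least $3/4$,
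\[
K'\ge K/4,\qquad |\Xi^{[k]}|+\sigma|\Tr S^{[k]}|\le\sqrt K,\qquad \hat b^{[k]}\le2 .
\]
We work on this event. We will construct a point at which $L_k$ is close to $\Phi_0$, and which becomes critical after the $K'$ entries are moved.

Let $f_1,f_2$ be the maps in \eqref{grad} for $L_k$. Put $\tilde y=f_2(x)$ and $\tilde x=f_1(\tilde y)$. Then $\chi(\tilde y)=\beta^{[k]}$ and $\partial_2L_k(\tilde x,\tilde y)=0$. By \eqref{Xi},
\begin{equation}\label{LkXi}
L_k(x,w)-\Phi_0=\Xi\big(\TT^{[k]}+(\chi(w)-\beta^{[k]})P_k\big),\qquad w\in\HH .
\end{equation}
Differentiating at $w=\tilde y$ and using \eqref{grad}, we get
\[
|\tilde x-x|\,\frac{|x+\tilde y|}{|\tilde x+\tilde y|}=2h\Re x,\qquad h:=\frac{|\Tr S^{[k]}|}{n\sigma}\le\frac2{\sqrt K},
\]
where we used $n\sigma^2\ge M/2$. Since $|x+\tilde y|\ge\Re x$, it follows that $|\tilde x-x|\le4h\Re x$.

For $w$ on the segment $[x,\tilde x]$, \eqref{schwarz} gives $|f_2(w)-\tilde y|\le Ch\Re\tilde y$. The formula for $\Lambda$ in \eqref{M}, applied to the scalar $\tilde y$, reads $4\Re x\Re\tilde y/|x+\tilde y|^2=\sigma^2\hat b^{[k]}$. Hence
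\[
|\partial_1L_k(w,\tilde y)|\le\frac{Cnh\Re\tilde y}{|x+\tilde y|^2}\le\frac{Cnh\sigma^2}{\Re x}\le\frac{C\sqrt K}{\Re x}.
\]
With \eqref{LkXi}, this shows that $|L_k(\tilde x,\tilde y)-\Phi_0|\le\sqrt K+C$.

Define $\tilde w$ by
\[
\frac1{\tilde x+\tilde w}=\frac1{\tilde x+\bar x}-\frac{\partial_1L_k(\tilde x,\tilde y)}{K'} .
\]
The right side equals $(1+O(K^{-1/2}))/(2\Re\tilde x)$, so $\tilde w\in\HH$ if $K$ is large. Replace the $K'$ unused entries $\bar x$ by $\tilde w$. The resulting function $\widetilde L_k$ has the critical point $(\tilde x,\tilde y)$, and $|\Im(\widetilde L_k-L_k)|\le\pi K$. By \eqref{lip}, $|\Im(\Phi_k-L_k(\tilde x,\tilde y))|\le2\pi K$. As $K$ is fixed, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rate}]
Split the process into $\lceil\log_2N\rceil$ stages, in each of which the size goes from $n$ to $\lceil n/2\rceil$. By Lemmas~\ref{l:exact}, \ref{l:half} and~\ref{l:JN}, the increment $Z$ of $\Im\Phi_k$ over a stage satisfies $\E\exp(c|Z|)\le2$, conditionally on the earlier stages. Hence $\E\exp(c|\Im\xi|)\le2N$ for every system.

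Apply this to \eqref{xiz} at $z=E\pm\sqrt\eta+\ii\eta$. As $\eta\downarrow0$, $\Im\xi(z)$ tends to $-\pi N(F_H-F)(E\pm)$. By Fatou's lemma,
\[
\E\exp\big(cN|(F_H-F)(E\pm)|\big)\le2N,\qquad E\in\R .
\]
By monotonicity, $\sup|F_H-F|\le1/N+\max_{j,\pm}|(F_H-F)(\gamma_j\pm)|$. Therefore
\[
\P\big(N\sup|F_H-F|>1+t\big)\le4N^2e^{-ct},
\]
which is the claim.
\end{proof}

\subsection{Gaps of the free convolution}
\begin{proof}[Proof of Theorem~\ref{t:sep}]
Write $d=d(E)$ and $\NN=\NN(E)$. We may assume that $\NN$ is large. The function $m$ is real and strictly increasing on $(E-d,E+d)$, so it has at most one zero there. On each side of $E$, choose a point $E'$ with $d/2\le|E'-E|\le3d/4$ whose distance from this zero is at least $d/8$. By monotonicity it suffices to prove $F_H(E')=F(E')$ at these two points. Fix one of them and set $\eta=d\,\NN^{-1/3}$.

The Nevanlinna representation of $\omega_\iota$ provides a positive measure $\nu_\iota$ with
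\[
\Omega_\iota(z,w):=\frac{\omega_\iota(z)-\omega_\iota(w)}{z-w}=1+\int\frac{\dd\nu_\iota(p)}{(p-z)(p-w)},\qquad\iota=A,B .
\]
By \eqref{sub}, $\nu_A+\nu_B$ is the representing measure of $-1/m$. So it gives no mass to $(E'-d/8,E'+d/8)$. Consequently,
\begin{equation}\label{Om}
\Omega_\iota(z,w)=\Omega_\iota(E',E')\big(1+O(\eta/d)\big),\qquad \Omega_\iota(E',E')\ge1,
\end{equation}
for $z,w$ within distance $2\eta$ of $E'$.

Let $l\ne l'$ belong to $\{1,\sqrt2,\sqrt3\}$. Consider the system \eqref{model} at $z_1=E'+\ii l\eta$ and the negative system at $z_2=E'-\ii l'\eta$. We have $S/\ell=1-m^{-1}(A-\omega_B)^{-1}$ and $\ell T=1-m^{-1}(B-\omega_A)^{-1}$. Evaluate $\Omega_\iota$ at $(\bar z_i,z_j)$. The resolvent identity and \eqref{sub} give
\[
\tr S_i^*S_j=\ell_i\ell_j\frac{\Omega_A-1}{\Omega_B},\qquad \tr T_i^*T_j=\frac{\Omega_B-1}{\ell_i\ell_j\Omega_A},\qquad
1-Q_{ij}=\frac{\Omega_A+\Omega_B-1}{\Omega_A\Omega_B}.
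\]
Moreover,
\[
X_i^*+X_j=Y_i^*+Y_j=\frac{z_j-\bar z_i}{2\ii},\qquad \bar x_i+x_j=\frac{z_j-\bar z_i}{\ii}\Big(\Omega_A-\frac12\Big),
\]
and the formula for $\bar y_i+y_j$ has $\Omega_B$ in place of $\Omega_A$. By \eqref{Om}, the two systems are comparable and $\varsigma\le C\eta/d$. At $z_1$ we have
\[
\sigma^2\ge|m|^2\Im\omega_A\Im\omega_B,\qquad 1-Q=\frac{\Im z_1\,\Im m}{|m|^2\Im\omega_A\Im\omega_B}.
\]
Hence $M_1\ge N\Im z_1\Im m(z_1)\ge c\,\NN^{1/3}$.

Apply Theorem~\ref{t:weak} with $K=c\,\NN^{1/3}$ to the pairs $l\ne l'$, and write $\xi_{(l)}=\xi(E'+\ii l\eta)$. With probability at least $1-C\exp(-\NN^c)$,
\[
|\xi_{(l)}-\overline{\xi_{(l')}}|\le C\NN^{-c}\qquad\text{for all }l\ne l' .
\]
There are three values of $l$. So all the numbers $\Im\xi_{(l)}$ and $\Re(\xi_{(l)}-\xi_{(l')})$ are $O(\NN^{-c})$ on this event.

Put $w=(\lambda-E')/\eta$. By \eqref{xiz}, $\xi_{(l)}=N\int\log(l+\ii w)\,\dd(\mu_H-\mu)$. The function
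\[
\varphi(w)=\log\frac{(w^2+2)^2}{(w^2+1)(w^2+3)}
\]
is positive and comparable to $(1+w^2)^{-2}$. Thus $N\int\varphi\,\dd\mu\le C\NN\eta^4/d^4=C\NN^{-1/3}$. The estimate on the real parts then gives $N\int\varphi\,\dd\mu_H\le C\NN^{-c}$. Choose real numbers $\beta_l$ with $\sum\beta_l=1$ and $\sum\beta_ll=\sum\beta_ll^3=0$. Expanding at infinity shows that
\[
\Big|\sum_l\beta_l\arctan\frac wl-\frac\pi2+\pi\mathbf 1(w\le0)\Big|\le C\varphi(w),\qquad w\in\R .
\]
Integrating against $\mu_H-\mu$ and using the estimate on the imaginary parts, we obtain
\begin{equation}\label{almost}
N|F_H(E')-F(E')|\le C\NN^{-c}.
\end{equation}

It remains to see that $NF(E')$ is an integer. Replace $A,B$ by $A\otimes I_j$, $B\otimes I_j$. This preserves $\mu$ and multiplies $N$ and $\NN$ by $j$. By \eqref{almost}, the distance from $jNF(E')$ to $\mathbb Z$ tends to zero as $j\to\infty$. Comparing $j$ and $j+1$ gives $NF(E')\in\mathbb Z$. For large $\NN$, \eqref{almost} therefore forces $F_H(E')=F(E')$.
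\end{proof}

\begin{proof}[Proof of \eqref{outside}]
Let $\varrho=d(E)/4$. For $\eta\ge\varrho/2$ the claim follows from \eqref{local}, so let $\eta<\varrho/2$. Put
\[
h(w)=\tr D\big(G(w)-(A-\omega_B(w))^{-1}\big).
\]
For each eigenvalue $\lambda$ of $A$, the function $(\lambda-\omega_B)^{-1}$ is the Stieltjes transform of a probability measure. These measures average to $\mu$, so they are supported in $\supp\mu$. On the event of Theorem~\ref{t:sep}, $h$ is therefore holomorphic near the disc $|w-E|\le\varrho$. On the boundary circle, $|(w-E)^2-\varrho^2|=2\varrho|\Im w|$. Cauchy's formula for $((w-E)^2-\varrho^2)h(w)$ gives
\[
N\varrho\,|h(z)|\le4\int_0^{2\pi}N|\Im w|\,|h(w)|\,\frac{\dd\varphi}{2\pi},\qquad w=E+\varrho e^{\ii\varphi}.
\]
By Section~\ref{s:strong}, applied to $D$ and $D^*$, we have $\E\exp(cN|\Im w||h(w)|)\le2$ for every non-real $w$. Jensen's and Markov's inequalities finish the proof of Theorem~\ref{t:local}.
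\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rig}]
If $N\sup|F_H-F|\le l$, then $F(\lambda_j)\ge(j-l)/N$ and $F_H(\gamma_{j+l})\ge j/N$. This gives the first claim. If $E<E_--(\gamma_j-E_-)$, then $\NN(E)\ge j/4$ and $F(E)=0$. Apply Theorem~\ref{t:sep} and let $E$ increase to $E_--(\gamma_j-E_-)$.
\end{proof}

\appendix
\section{Concentration inequalities}\label{a:conc}

\begin{lem}\label{l:sphere}
Let $u$ be uniform on the unit sphere of $\R^n$ or $\C^n$, and let $Z$ be a complex matrix. Then $u^*Zu-\tr Z$ is centered, and its $L^p$ norm is at most $Cp\|Z\|_2/n$ for $p\ge1$.
\end{lem}

\begin{proof}
We may assume $\tr Z=0$. Write $u=\mathbf g/\|\mathbf g\|$ with $\mathbf g$ standard Gaussian. Then $n\,u^*Zu=\E[\mathbf g^*Z\mathbf g\,|\,u]$. The claim follows from the standard bound $\|\mathbf g^*Z\mathbf g\|_{L^p}\le Cp\|Z\|_2$ for centered Gaussian quadratic forms.
\end{proof}

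\begin{lem}[Burkholder--Rosenthal inequality, see \cite{Hit}]\label{l:BR}
For martingale differences $Z_k$ and $p\ge2$,
\[
\Big\|\max_l\Big|\sum_{k\le l}Z_k\Big|\Big\|_{L^p}\le Cp\,\Big\|\Big(\sum_k\E_{k-1}|Z_k|^2\Big)^{1/2}\Big\|_{L^p}+Cp\Big(\sum_k\E|Z_k|^p\Big)^{1/p}.
\]
\end{lem}

We combine this with a consequence of Markov's inequality: if $\|Z\|_{L^p}\le Cp^C\delta$ for all $p\ge2$, then $\P(|Z|>t\delta)\le C\exp(-t^c)$. The next lemma is a form of the John--Nirenberg inequality.

\begin{lem}\label{l:JN}
Let $Z_0,\dots,Z_l$ be real and adapted. Suppose that $|Z_{k+1}-Z_k|\le C_1$ and $\P(|Z_l-Z_k|>C_1\,|\,\FF_k)\le1/4$ for all $k$. Then $\E[\exp(c|Z_l-Z_0|/C_1)\,|\,\FF_0]\le2$.
\end{lem}

\begin{proof}
Given $\FF_k$, let $p$ be the probability that $|Z_j-Z_k|>2C_1$ for some $j>k$. Applying the hypothesis at the first such $j$ gives $\frac34p\le\frac14$. At that time $|Z_j-Z_k|\le3C_1$. Iterating, we get $\P(\max_k|Z_k-Z_0|>3jC_1\,|\,\FF_0)\le3^{-j}$ for all integers $j\ge1$.
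\end{proof}

\section{The final steps of the martingale}\label{a:end}

\begin{lem}\label{l:end}
There is an absolute constant $\delta_0>0$ with the following property. Suppose that a system satisfies $\tau(q+n|\tr S|^2)\le\delta^2$ at time $k_1$, where $0<\delta\le\delta_0$. Then, given $\FF_{k_1}$, we have $|\xi-\Xi^{[k_1]}|\le5\delta^{1/2}$ with probability at least $1-\exp(-\delta^{-c})$.
\end{lem}

\begin{proof}
Condition on $\FF_{k_1}$ and on the whole permutation $\pi$. We use the Hilbert space norm given by $\|Z\|_\circ^2=\|Z\|_2^2+|\Tr Z|^2$, which is at most $2\|Z\|_1^2$. Put
\[
\varpi_k=\frac{\|S^{[k]}\|_\circ}{N-k},\qquad \Theta=\|UTU^*-\TT^{[k_1]}\|_2 .
\]
The hypothesis says that $\varpi_{k_1}\Theta\le\delta$. The increments $\dd\TT=t(uu^*-P_k/n)$ are orthogonal in the Hilbert--Schmidt sense, so the sum of $|t|^2$ over the remaining steps is at most $2\Theta^2$. The deterministic numbers $\vartheta=2|t|\varpi_{k_1}$ thus satisfy $\sum\vartheta^2\le8\delta^2$.

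Consider a time with $\varpi_k\le2\varpi_{k_1}$ and $n>\delta^{-1/2}$. We use the symbol $\prec$ and the convention on bad steps from the proof of Proposition~\ref{p:step}. We have $\|tS/n\|_2\le\vartheta$ and $\|W-S\|_1\le C\vartheta\|S\|_\circ$. Lemma~\ref{l:sphere} gives $tg\prec\vartheta$ and $\|Su\|^2+\|S^*u\|^2\prec\|S\|_\circ^2/n$. By Lemma~\ref{l:alg}, on a good step,
\begin{equation}\label{endexp}
\dd\Xi=-\la tS\ra+O_\prec(\vartheta^2),\qquad \|SJ-S-S\,\dd\TT\,S\|_1\prec\vartheta^2\|S\|_\circ .
\end{equation}
Here $\la tS\ra$ and $S\,\dd\TT\,S$ are centered with respect to $u$. Their sizes are $\la tS\ra\prec\vartheta$ and $\|S\,\dd\TT\,S\|_1\prec\vartheta\|S\|_\circ$.

For any matrix $Z$ we have $\|P'ZP'\|_\circ^2=\|Z\|_\circ^2-\mathfrak q(Z)$, where
\[
\mathfrak q(Z)=\|Zu\|^2+\|Z^*u\|^2+2\Re\big(\overline{\Tr Z}\,u^*Zu\big)-2|u^*Zu|^2 .
\]
Since $SJu=Wu/(1-tg)$ and $u^*SJ=u^*W/(1-tg)$, we have $\mathfrak q(SJ)=\mathfrak q(S)+O_\prec(\vartheta\|S\|_\circ^2/n)$. Also $\mathfrak q(S)\prec\|S\|_\circ^2/n$, and its mean is $(2/n+O(n^{-2}))\|S\|_\circ^2$. To first order, this mean cancels the change of normalization from $n^2$ to $(n-1)^2$. Together with \eqref{endexp}, we obtain
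\[
\varpi_{k+1}^2-\varpi_k^2=\varpi_{k_1}^2\big(Z_{k+1}+O_\prec(\vartheta^2+n^{-2})\big),
\]
where $Z_{k+1}$ is centered and $Z_{k+1}\prec\vartheta+1/n$.

Stop at the first time at which $\varpi_k>2\varpi_{k_1}$, or a bad step has occurred, or $n\le\delta^{-1/2}$. By Lemma~\ref{l:BR}, the partial sums of the last bracket have $L^p$ norm at most $Cp^C\delta^{1/4}$. Those of the expansion of $\dd\Xi$ have $L^p$ norm at most $Cp^C\delta$. A bad step occurs with probability at most $\sum(Cp^C\vartheta)^p\le(Cp^C\delta)^p$. So, with probability at least $1-\exp(-\delta^{-c})$, we stop at a time $k$ with
\[
n\le\delta^{-1/2},\qquad \varpi_k\le2\varpi_{k_1},\qquad |\Xi^{[k]}-\Xi^{[k_1]}|\le\delta^{1/2}.
\]
At that time $\|S^{[k]}(UTU^*-\TT^{[k]})\|_1\le2n\varpi_{k_1}\Theta\le2\delta^{1/2}$. Following the segment from $\TT^{[k]}$ to $UTU^*$ gives $|\xi-\Xi^{[k]}|\le4\delta^{1/2}$.
\end{proof}

\begin{thebibliography}{99}
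\bibitem{BS} Z. D. Bai, J. W. Silverstein, \emph{Exact separation of eigenvalues of large dimensional sample covariance matrices}, Ann. Probab. 27 (1999).
\bibitem{BES1} Z. Bao, L. Erd\H os, K. Schnelli, \emph{Local stability of the free additive convolution}, J. Funct. Anal. 271 (2016).
\bibitem{BES2} Z. Bao, L. Erd\H os, K. Schnelli, \emph{Local law of addition of random matrices on optimal scale}, Comm. Math. Phys. 349 (2017).
\bibitem{BES3} Z. Bao, L. Erd\H os, K. Schnelli, \emph{Convergence rate for spectral distribution of addition of random matrices}, Adv. Math. 319 (2017).
\bibitem{BES4} Z. Bao, L. Erd\H os, K. Schnelli, \emph{Spectral rigidity for addition of random matrices at the regular edge}, J. Funct. Anal. 279 (2020), arXiv:1708.01597.
\bibitem{BSX} Z. Bao, K. Schnelli, Y. Xu, \emph{Central limit theorem for mesoscopic eigenvalue statistics of the free sum of matrices}, Int. Math. Res. Not. (2022), arXiv:2001.07661.
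\bibitem{BB} S. Belinschi, H. Bercovici, \emph{A new approach to subordination results in free probability}, J. Anal. Math. 101 (2007).
\bibitem{BBCF} S. Belinschi, H. Bercovici, M. Capitaine, M. F\'evrier, \emph{Outliers in the spectrum of large deformed unitarily invariant models}, Ann. Probab. 45 (2017).
\bibitem{BV} H. Bercovici, D. Voiculescu, \emph{Free convolution of measures with unbounded support}, Indiana Univ. Math. J. 42 (1993).
\bibitem{BHNY} P. Bourgade, C. Hughes, A. Nikeghbali, M. Yor, \emph{The characteristic polynomial of a random unitary matrix: a probabilistic approach}, Duke Math. J. 145 (2008).
\bibitem{BMP} P. Bourgade, K. Mody, M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022).
\bibitem{CMS} C. Cacciapuoti, A. Maltsev, B. Schlein, \emph{Bounds for the Stieltjes transform and the density of states of Wigner matrices}, Probab. Theory Related Fields 163 (2015).
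\bibitem{Cha} S. Chatterjee, \emph{Concentration of Haar measures, with an application to random matrices}, J. Funct. Anal. 245 (2007).
\bibitem{CL} Z. Che, B. Landon, \emph{Local spectral statistics of the addition of random matrices}, Probab. Theory Related Fields 175 (2019).
\bibitem{CM} B. Collins, C. Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem{CBG} F. Concetti, D. Belius, G. Genovese, \emph{Variational formula for the logarithmic potential of free additive convolutions}, arXiv:2506.19064.
\bibitem{DL} D. Dai, C. Lu, \emph{On the eigenvalue rigidity of the Jacobi unitary ensemble}, arXiv:2511.18967.
\bibitem{Haa} U. Haagerup, \emph{On Voiculescu's $R$- and $S$-transforms for free non-commuting random variables}, Fields Inst. Commun. 12 (1997).
\bibitem{Hit} P. Hitczenko, \emph{Best constants in martingale version of Rosenthal's inequality}, Ann. Probab. 18 (1990).
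\bibitem{HL} J. Huang, B. Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields 175 (2019).
\bibitem{JP} H. C. Ji, J. Park, \emph{Tracy--Widom limit for free sum of random matrices}, arXiv:2110.05147.
\bibitem{JN} F. John, L. Nirenberg, \emph{On functions of bounded mean oscillation}, Comm. Pure Appl. Math. 14 (1961).
\bibitem{Kar1} V. Kargin, \emph{A concentration inequality and a local law for the sum of two random matrices}, Probab. Theory Related Fields 154 (2012).
\bibitem{Kar2} V. Kargin, \emph{Subordination for the sum of two random matrices}, Ann. Probab. 43 (2015).
\bibitem{Leh} F. Lehner, \emph{On the computation of spectra in free probability}, J. Funct. Anal. 183 (2001).
\bibitem{Mor} P. Moreillon, \emph{Density of the free additive convolution of multi-cut measures}, arXiv:2209.15607.
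\bibitem{MS} P. Moreillon, K. Schnelli, \emph{The support of the free additive convolution of multi-cut measures}, arXiv:2201.05582.
\bibitem{vSW} P. von Soosten, S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).
\bibitem{Voi} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. 104 (1991).
\end{thebibliography}

\end{document}
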